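\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools,enumerate,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{remark}[equation]{Remark}

\newcommand\step[2]{\medbreak\noindent{\bf Step #1.} {\sl #2}\smallbreak}
\newcommand\RR{{\mathbb R}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\TT{{\mathbb T}}
\newcommand\Sph{{\mathbb S}}
\newcommand\cO{\mathcal O}
\newcommand\cU{\mathcal U}
\newcommand\eps{\epsilon}
\newcommand\id{\operatorname{id}}

\begin{document}

\title[Expansive systems are hyperbolic sets]{Expansive systems are hyperbolic sets, and Bowen's realization problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every expansive homeomorphism of a compact metric space is topologically conjugate to a hyperbolic set of a symplectic polynomial automorphism, and that every expansive flow without fixed points is orbit equivalent to a hyperbolic set of a polynomial vector field. The proof embeds the space by Weierstrass-type sums and then applies Whitney's extension theorem.

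It follows that the basic sets of Axiom A diffeomorphisms are exactly the transitive Smale spaces, and that all of them occur in structurally stable diffeomorphisms of spheres. This yields an algorithm for a problem posed by Bowen in 1978: to decide which quotients of subshifts of finite type come from Axiom A diffeomorphisms. We also realize the geodesic flow of any torsion-free non-elementary hyperbolic group as a basic set of a smooth Axiom A flow.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(X,d)$ is a nonempty compact metric space and conjugacies are topological. A diffeomorphism is \emph{Axiom A} if its non-wandering set is compact, hyperbolic, and equal to the closure of the periodic points. The manifold is not assumed to be compact unless we say so. The non-wandering set then splits into finitely many transitive pieces, the \emph{basic sets} \cite{Smale}.

Much of the theory of basic sets uses only two topological properties of a homeomorphism $T:X\to X$:
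\begin{itemize}
\item $T$ is \emph{expansive} if there is $\eps>0$ such that $\sup_{n\in\ZZ}d(T^nx,T^ny)\leq\eps$ implies $x=y$;
\item $T$ has \emph{local product structure} if for every $\eps>0$ there is $\delta>0$ such that, whenever $d(x,y)\leq\delta$, some $z\in X$ satisfies $d(T^nz,T^nx)\leq\eps$ for all $n\geq0$ and $d(T^nz,T^ny)\leq\eps$ for all $n\leq0$.
\end{itemize}
A system with both properties is a \emph{Smale space}. Up to a change of metric, this is Ruelle's notion \cite{Ruelle,Ombach}. We show that these axioms describe nothing more than the smooth systems from which they were abstracted.

\begin{theorem}\label{thm-axiomA}
For a homeomorphism $T:X\to X$, the following are equivalent:
\begin{enumerate}[(i)]
\item $(X,T)$ is a Smale space in which every point is non-wandering;
\item $T$ is conjugate to the non-wandering set of an Axiom A diffeomorphism;
\item $T$ is conjugate to the non-wandering set of a $C^\infty$ Axiom A diffeomorphism of a Euclidean space;
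\item some sphere carries a structurally stable $C^\infty$ Axiom A diffeomorphism whose non-wandering set is the disjoint union of a sink, a source, and two compact invariant sets conjugate to $T$.
\end{enumerate}
In particular, $T$ is conjugate to a basic set of an Axiom A diffeomorphism of a closed manifold if and only if it is a transitive Smale space.
\end{theorem}

Our starting point was a problem of Bowen \cite[p.~13]{Bowen}, recalled by Buzzi in his study of Bowen factors \cite[Sec.~2.3]{Buzzi}. Two zero-one matrices $A,B$ of the same size define a subshift of finite type $\Sigma_A$ and a relation on it:
$$
 x\approx y\iff\forall n\in\ZZ\quad B(x_n,y_n)=1 .
$$
Markov partitions present every basic set as a quotient $\Sigma_A/{\approx}$. Bowen asked how to tell from $A$ and $B$ whether $\approx$ is transitive and whether the quotient comes from a uniformly hyperbolic system. The quotients are Fried's \emph{finitely presented systems} \cite{Fried}. Some of them, such as the even shift, are not Smale spaces.

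\begin{theorem}\label{thm-Bowen}
There is an algorithm which, given $A$ and $B$, decides whether $\approx$ is transitive and whether it is an equivalence relation. In the latter case it also decides whether the shift on $\Sigma_A/{\approx}$ is conjugate to:
\begin{enumerate}[(a)]
\item a locally maximal hyperbolic set;
\item the non-wandering set of an Axiom A diffeomorphism;
\item a basic set of an Axiom A diffeomorphism of a closed manifold.
\end{enumerate}
\end{theorem}

There is a similar characterization in continuous time (see Section~\ref{s-def} for the definitions).

\begin{theorem}\label{thm-flows}
A flow without fixed points on $X$ is orbit equivalent to a basic set of a $C^\infty$ Axiom A flow on a sphere if and only if it is expansive, transitive, and has local product structure.
\end{theorem}

\begin{corollary}\label{cor-groups}
The Gromov geodesic flow of any torsion-free non-elementary hyperbolic group is orbit equivalent to a basic set of a $C^\infty$ Axiom A flow on a sphere.
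\end{corollary}

Delarue, Monclair and Sanders \cite{DMS} built Axiom A models of these flows, with much more geometric structure, for groups having a projective Anosov representation. Corollary~\ref{cor-groups} needs no linear representation.

\subsection{General theorem}
These results follow from a theorem in which expansiveness is the only assumption. To a function $U:\RR^N\to\RR$ we associate the \emph{H\'enon map}
$$
 H_U:\RR^{2N}\to\RR^{2N},\qquad H_U(q,p)=(\nabla U(q)-p,\;q).
$$
If $U$ is a polynomial, then $H_U$ is a symplectic polynomial automorphism.

\begin{maintheorem}
Let $X$ be a compact metric space.
\begin{enumerate}
\item A homeomorphism of $X$ is expansive if and only if it is conjugate to a hyperbolic set of $H_U$ for some $N$ and some polynomial $U:\RR^N\to\RR$.
\item A flow without fixed points on $X$ is expansive if and only if it is orbit equivalent to a hyperbolic set of a polynomial vector field on some $\RR^N$.
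\end{enumerate}
In both cases, the hyperbolic set is locally maximal if and only if the given system has local product structure.
\end{maintheorem}

The ``if'' parts of (1) and (2) are classical, and so is the last sentence. What we prove is the existence of the smooth models.

\subsection{Further results, comments, and questions}

\subsubsection*{Ingredients of the proof}
An expansive homeomorphism has a metric in which distances decay exponentially with the separation time (Fathi \cite{Fathi}). We take a Lipschitz observable $c$ and use as coordinates finitely many sums
$$
 \sum_{k\geq0}e^{-\kappa k}c(T^{\pm k}x)
$$
with \emph{small} $\kappa>0$. In these coordinates $T$ is a hyperbolic linear map plus a term built from $c$. The sums are so irregular that $c$, viewed as a function of them, has zero derivative. Whitney's extension theorem then gives a map with constant hyperbolic differential on the embedded copy of $X$.

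These tools have a history. That a function with zero derivative on a connected set need not be constant was discovered by Whitney \cite{Whitney35}. Sums over all scales give Assouad's embedding theorem \cite{Assouad}. Recovering a state from finitely many linear filters of an observable is the principle of Luenberger observers in control theory \cite{AP}. For flows, we adapt the chain argument of Frink \cite{Frink}, on which Fathi's metric rests, and we construct a time change that synchronizes nearby orbits.

\subsubsection*{Earlier realization results}
Williams realized subshifts of finite type and generalized solenoids as basic sets \cite{Williams70,Williams74}. Ma\~n\'e \cite{Mane77} embedded quasi-Anosov diffeomorphisms as hyperbolic sets. Barge and Kwapisz \cite{BK} showed that certain pseudo-Anosov maps embed almost everywhere into toral automorphisms. For general systems, the results known to us concern the space rather than the map: $X$ has finite dimension \cite{Mane79}, and a mixing Smale space with a suitable metric has a bi-Lipschitz embedding into Euclidean space \cite{Gero}. The Main Theorem applies, for instance, to every pseudo-Anosov map of a closed surface.

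\subsubsection*{Bowen factors}
The expansive homeomorphisms are the continuous factors of compact subshifts whose fibers are described by a relation on the alphabet, as $\approx$ is above (see \cite{Fried}). This is the \emph{Bowen property} of \cite{BB,Buzzi}. Hence, in the compact setting, the existence of a coding with the Bowen property characterizes hyperbolic sets up to conjugacy.

\subsubsection*{Time changes}
In Theorem~\ref{thm-flows}, orbit equivalence cannot be replaced by conjugacy. Indeed, a basic set has a unique measure of maximal entropy, whereas a suspension of a full shift under a continuous roof may have several \cite{KT}.

\subsubsection*{Closed manifolds}
On a closed manifold, an Axiom A diffeomorphism has an attractor and a repeller. If it has a single basic set, it is therefore Anosov. This is why extra pieces appear in item (iv) of Theorem~\ref{thm-axiomA}. It also shows that requiring a \emph{closed} manifold in item (b) of Theorem~\ref{thm-Bowen} gives a different problem, which contains the recognition of Anosov diffeomorphisms. We do not solve that problem.

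\medbreak\noindent{\bf Question 1.} {\it Can one decide whether $\Sigma_A/{\approx}$ is conjugate to an Anosov diffeomorphism? To a hyperbolic attractor?}

\subsubsection*{Dimension}
Our proof gives no useful bound on $N$.

\medbreak\noindent{\bf Question 2.} {\it Can the dimension of the ambient manifold be bounded in terms of the topological dimension of $X$?}

\subsection{Outline of the paper}
Section~\ref{s-def} collects definitions and classical facts. Section~\ref{s-maps} proves the Main Theorem for homeomorphisms. Sections~\ref{s-sync} and~\ref{s-flows} prove it for flows. We deduce Theorems~\ref{thm-axiomA} and~\ref{thm-flows} in Section~\ref{s-axiomA} and Theorem~\ref{thm-Bowen} in Section~\ref{s-Bowen}. The appendices treat non-invertible maps and hyperbolic groups.

\section{Definitions and first properties}\label{s-def}

\subsection{Topological dynamics}
A system is \emph{transitive} if the $\omega$-limit set of some point is the whole space. Let $\varphi$ be a continuous flow on $X$ without fixed points.

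Following Bowen and Walters \cite{BW}, $\varphi$ is \emph{expansive} if for every $\eps>0$ there is $\delta>0$ with the following property. If $h:\RR\to\RR$ is continuous, $h(0)=0$, and $d(\varphi_tx,\varphi_{h(t)}y)\leq\delta$ for all $t$, then $y=\varphi_tx$ for some $|t|<\eps$.

The flow has \emph{local product structure} if for every $\eps>0$ there is $\delta>0$ with the following property. If $d(x,y)\leq\delta$, there are $z\in X$ and an increasing homeomorphism $h$ of $\RR$ fixing $0$ such that
$$
 d(\varphi_{h(t)}z,\varphi_tx)\leq\eps\ \text{ for }t\geq0,\qquad
 d(\varphi_{h(t)}z,\varphi_ty)\leq\eps\ \text{ for }t\leq0 .
$$
An \emph{orbit equivalence} is a homeomorphism sending oriented orbits to oriented orbits. It preserves expansiveness \cite{BW}, local product structure, and transitivity.

We will use Conley's theorem \cite{Conley}: on a compact space, the restriction of the dynamics to any chain recurrence class is chain transitive.

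\subsection{Hyperbolic sets}
A compact invariant set $\Lambda$ of a $C^1$ diffeomorphism is \emph{hyperbolic} if the tangent bundle over $\Lambda$ has a continuous invariant splitting $E^s\oplus E^u$, where $E^s$ is uniformly exponentially contracted in the future and $E^u$ in the past. For a $C^1$ vector field $V$ without zeros on $\Lambda$, the splitting is $E^s\oplus\RR V\oplus E^u$. The set $\Lambda$ is \emph{locally maximal} if it has a neighborhood, called \emph{isolating}, that contains no complete orbit outside $\Lambda$. A flow is \emph{Axiom A} if its non-wandering set is the disjoint union of finitely many hyperbolic zeros and a hyperbolic set in which closed orbits are dense.

The following facts hold for diffeomorphisms and for flows. See \cite[Sec.~6.4 and Chap.~18]{KH} and \cite[Chaps.~5 and~6]{FH}.
\begin{itemize}
\item[(H1)] The dynamics on a hyperbolic set is expansive.
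\item[(H2)] A hyperbolic set is locally maximal if and only if the dynamics on it has local product structure. In that case, periodic orbits are dense in the non-wandering set of the restricted dynamics.
\item[(H3)] If $\Lambda$ is hyperbolic, any diffeomorphism (resp.\ vector field) that is $C^1$ close enough to the given one on a compact neighborhood of $\Lambda$ has a hyperbolic set conjugate (resp.\ orbit equivalent) to $\Lambda$.
\item[(H4)] The basic sets of an Axiom A system are transitive and locally maximal.
\end{itemize}

\subsection{Whitney extensions}
Let $Z\subset\RR^N$ be compact and let $g:Z\to\RR^m$. We need two cases of Whitney's extension theorem \cite{Whitney34}. The hypotheses are meant uniformly in $z,z'\in Z$ as $|z'-z|\to0$.
\begin{itemize}
\item[(W1)] If $r\geq1$ is an integer and $g(z')-g(z)=o(|z'-z|^r)$, then $g$ has a $C^r$ extension to $\RR^N$ whose derivatives of orders $1,\dots,r$ vanish on $Z$.
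\item[(W2)] If $P$ is a continuous field of linear maps on $Z$ and $g(z')-g(z)-P(z)(z'-z)=o(|z'-z|)$, then $g$ has a $C^1$ extension to $\RR^N$ whose differential on $Z$ is $P$.
\end{itemize}
The letter $C$ denotes constants that may change from line to line and do not depend on the points being compared.

\section{Hyperbolic models of homeomorphisms}\label{s-maps}

\subsection{Finitely many Laplace transforms}
The difference between the values of an observable along two nearby orbits is a signal that becomes visible at the separation time. The next lemma says that finitely many exponential averages detect all such signals. Let $\TT$ be $\ZZ$ with the counting measure or $\RR$ with the Lebesgue measure, and let $\TT_+:=\TT\cap[0,\infty)$.

\begin{lemma}\label{lem-Laplace}
Fix $m\geq1$, $C,\eta>0$ and $0<\kappa<\lambda$. There are $\eta'>0$ and finitely many numbers $\kappa_1,\dots,\kappa_J\in(0,\kappa]$ with the following property. If $n\in\TT_+$ and $\Delta:\TT_+\to\RR^m$ is $C$-Lipschitz with
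$$
 |\Delta(n)|\geq\eta\quad\text{and}\quad\forall t\in\TT_+\ \ |\Delta(t)|\leq C\min(1,e^{\lambda(t-n)}),
$$
then
$$
 \max_{1\leq j\leq J}\Bigl|\int_{\TT_+}e^{-\kappa_jt}\Delta(t)\,dt\Bigr|\geq\eta'e^{-\kappa n}.
$$
\end{lemma}

\begin{proof}
Let $(\kappa_j)_{j\geq1}$ be dense in $(0,\kappa]$. Suppose that, for each $i$, the conclusion with $J=i$ and $\eta'=1/i$ fails for some $n_i$ and $\Delta_i$. Set $g_i(t):=\Delta_i(n_i+t)$ for $t\geq-n_i$ and $g_i(t):=0$ for $t<-n_i$. Since $\kappa_j\leq\kappa$,
$$
 \Bigl|\int_\TT e^{-\kappa_jt}g_i(t)\,dt\Bigr|\leq\frac1i\qquad(j\leq i).
$$
Pass to a subsequence along which $n_i$ converges in $[0,\infty]$. By the Arzel\`a--Ascoli theorem, we can also assume that $g_i$ converges almost everywhere, and locally uniformly on $\TT_+$, to some $g$. This limit is continuous on $\TT_+$ and $|g(0)|\geq\eta$, so it is not zero almost everywhere.

All these functions are bounded by $C\min(1,e^{\lambda t})$. Hence $\hat g(z):=\int_\TT e^{-zt}g(t)\,dt$ is holomorphic on the strip $0<\Re z<\lambda$ and, by dominated convergence, vanishes at every $\kappa_j$. So $\hat g=0$. On the line $\Re z=\kappa$, this says that the integrable function $e^{-\kappa t}g(t)$ has zero Fourier transform, a contradiction.
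\end{proof}

\subsection{A model with constant differential}

\begin{theorem}\label{thm-constant}
Let $T:X\to X$ be an expansive homeomorphism and let $r\geq2$ be an integer. There are a $C^r$ function $U:\RR^N\to\RR$ and a topological embedding $\iota:X\to\RR^{2N}$ such that $H_U\circ\iota=\iota\circ T$ and $DH_U$ is a constant matrix on $\iota(X)$, with no eigenvalue of modulus $1$.
\end{theorem}

\begin{proof}$ $

\step{1}{An observable.}
By Fathi's theorem \cite[Thm.~5.1]{Fathi}, we may replace $d$ by a metric defining the same topology for which there are $\lambda,\eps>0$ with
$$
 \forall x,y\quad\max\bigl(d(Tx,Ty),d(T^{-1}x,T^{-1}y)\bigr)\geq\min\bigl(e^\lambda d(x,y),\eps\bigr).
$$
For $x\neq y$, let $n(x,y):=\min\{|k|:d(T^kx,T^ky)\geq\eps\}$. The numbers $m_i:=\max_{|k|\leq i}d(T^kx,T^ky)$ satisfy $m_{i+1}\geq e^\lambda m_i$ as long as $i+1<n(x,y)$. Hence $n(x,y)$ is finite and
\begin{equation}\label{eq-decay}
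 \forall k\in\ZZ\quad d(T^kx,T^ky)\leq Ce^{-\lambda(n(x,y)-|k|)}.
\end{equation}
Pick an $\eps/4$-dense set $\{x_1,\dots,x_m\}$ and let $c(x):=(d(x,x_i))_{1\leq i\leq m}$. The map $c$ is Lipschitz, and $|c(x)-c(y)|\geq\eps/2$ whenever $d(x,y)\geq\eps$.

\step{2}{The embedding.}
Let $x\neq y$ and $n:=n(x,y)$. For at least one choice of sign, the sequence $\Delta(k):=c(T^{\pm k}x)-c(T^{\pm k}y)$ satisfies the hypotheses of Lemma~\ref{lem-Laplace}, with constants independent of $x,y$. Apply the lemma with $\kappa:=\lambda/(r+1)$ and define
$$
 a_j(x):=\sum_{k\geq0}e^{-\kappa_jk}c(T^{-k}x),\qquad b_j(x):=\sum_{k\geq0}e^{-\kappa_jk}c(T^kx).
$$
The continuous map $\Phi:=(a_j,b_j)_{1\leq j\leq J}:X\to\RR^N$, where $N=2mJ$, satisfies
\begin{equation}\label{eq-lower}
 |\Phi(x)-\Phi(y)|\geq\eta'e^{-\lambda n(x,y)/(r+1)}.
\end{equation}
In particular, it is injective.

\step{3}{The potential.}
We have $a_j=c+e^{-\kappa_j}a_j\circ T^{-1}$ and $b_j=c+e^{-\kappa_j}b_j\circ T$. Therefore
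\begin{align*}
 a_j\circ T+a_j\circ T^{-1}&=2\cosh(\kappa_j)\,a_j+c\circ T-e^{\kappa_j}c,\\
 b_j\circ T+b_j\circ T^{-1}&=2\cosh(\kappa_j)\,b_j+c\circ T^{-1}-e^{\kappa_j}c.
\end{align*}
We write this as $\Phi\circ T+\Phi\circ T^{-1}=M\Phi+\gamma$, where $M$ is the diagonal matrix with entries $2\cosh\kappa_j$ and $\gamma$ is linear in $c$, $c\circ T$ and $c\circ T^{-1}$. By \eqref{eq-decay} for $|k|\leq1$ and \eqref{eq-lower},
$$
 |\gamma(x)-\gamma(y)|\leq Ce^{-\lambda n(x,y)}\leq C|\Phi(x)-\Phi(y)|^{r+1}.
$$
By (W1), $\gamma=G\circ\Phi$ for a $C^r$ map $G:\RR^N\to\RR^N$ whose first and second derivatives vanish on $\Phi(X)$. Let
$$
 U(q):=\tfrac12\langle Mq,q\rangle+\langle G(q),q\rangle .
$$
At any $q\in\Phi(X)$, we have $\nabla U(q)=Mq+G(q)$, and the Hessian of $U$ is $M$. Thus $\nabla U\circ\Phi=\Phi\circ T+\Phi\circ T^{-1}$, and $\iota(x):=(\Phi(x),\Phi(T^{-1}x))$ satisfies $H_U\circ\iota=\iota\circ T$. On $\iota(X)$,
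$$
 DH_U=\begin{pmatrix}M&-I\\ I&0\end{pmatrix},
$$
and the eigenvalues of this matrix are the numbers $e^{\pm\kappa_j}$.
\end{proof}

\begin{proof}[Proof of the Main Theorem for homeomorphisms]
Let $T$ be expansive and apply Theorem~\ref{thm-constant} with $r=2$. Then $\iota(X)$ is a hyperbolic set of the $C^1$ diffeomorphism $H_U$. Approximate $U$ by a polynomial in the $C^2$ topology on a large ball and apply (H3). The converse is (H1), and the statement on local maximality is (H2).
\end{proof}

\begin{remark}
Theorem~\ref{thm-constant} is false for $r=\infty$ when $X$ is connected and has more than one point. Indeed, let $L$ be the constant differential. By Sard's theorem, each coordinate of $H_U-L$ would be constant on $\iota(X)$. But a hyperbolic affine map has only one bounded orbit. This is why we first work in finite smoothness and then perturb.
\end{remark}

\section{Synchronizing an expansive flow}\label{s-sync}

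For a flow that is only continuous, nearby orbits may drift apart in time at an uncontrolled rate. In this section we remove the drift by a time change, and obtain a substitute for \eqref{eq-decay}.

\begin{proposition}\label{prop-sync}
Let $\varphi$ be an expansive flow without fixed points on $X$. There are a flow $\psi$ with the same oriented orbits, a set $\cO$ of continuous real functions on $X$, and numbers $\eps_0,\lambda>0$ with the following properties.
\begin{itemize}
\item[(O1)] Each $c\in\cO$ is differentiable along $\psi$, and its derivative $\dot c$ belongs to $\cO$.
\item[(O2)] $\cO$ separates points, and for each $x$ there is $c\in\cO$ with $\dot c(x)\neq0$.
\item[(O3)] For all close enough $x,y$, there is $\sigma\in\RR$, tending uniformly to $0$ with $d(x,y)$, such that the following holds. Let $x':=\psi_\sigma x$ and $n:=\inf\{|s|:d(\psi_sx',\psi_sy)\geq\eps_0\}\leq\infty$. Then
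$$
 \forall c\in\cO\ \ \forall s\in\RR\qquad|c(\psi_sx')-c(\psi_sy)|\leq C_c\,e^{-\lambda(n-|s|)},
$$
where $C_c$ does not depend on $x,y,s$.
\end{itemize}
\end{proposition}

Note that $n\to\infty$ uniformly as $d(x,y)\to0$.

\subsection{Cross-sections}
We take the union of a finite family of disjoint local cross-sections, as in \cite{BW} and \cite[Sec.~2]{KS}. This gives compact sets $K\subset S\subset X$, a relatively open set $S^*\subset S$ containing $K$, and $\zeta,L>0$ such that:
\begin{itemize}
\item[(S1)] two distinct times at which an orbit meets $S$ differ by more than $2\zeta$;
\item[(S2)] $\varphi_{(-\eps,\eps)}(S^*)$ is open for all small $\eps>0$;
\item[(S3)] $\varphi_{(0,L)}(x)$ meets $K$ for all $x$.
\end{itemize}
Fix a bound on $|t|$ and a compact set $K'\subset S^*$. By compactness, (S1) and (S2) give:
\begin{itemize}
\item[(C1)] if $\varphi_tx$ and $\varphi_{t'}y$ lie in $S$ and $|t-t'|\leq\zeta$, then $|t-t'|$ and $d(\varphi_tx,\varphi_{t'}y)$ tend uniformly to $0$ with $d(x,y)$;
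\item[(C2)] if $d(x,y)$ is small enough and $\varphi_tx\in K'$, then $\varphi_{t'}y\in S$ for some $t'$ with $|t-t'|\leq\zeta/2$.
\end{itemize}
These statements also hold, with other constants, for any time change of $\varphi$.

\subsection{A transverse metric}
Call two pairs $(u,v),(u',v')\in S\times S$ \emph{adjacent} if
$$
 u'=\varphi_tu,\quad v'=\varphi_{t'}v\quad\text{with}\quad|t|,|t'|\leq L+\zeta,\quad|t-t'|\leq\zeta .
$$
This is a symmetric relation. Choose $\delta>0$ so small that (C2) applies with $K'=K$ and $|t|\leq L$ whenever $d(x,y)\leq\delta$, and so that:
\begin{itemize}
\item[(E)] if $(u_k,v_k)_{k\in\ZZ}$ are successively adjacent pairs, with times $t_k\geq2\zeta$, and $d(u_k,v_k)\leq\delta$ for all $k$, then $u_0=v_0$.
\end{itemize}
To obtain (E), note that $|t_k-t'_k|$ is small by (C1). The piecewise affine reparametrization that matches each $u_k$ with $v_k$ therefore keeps the two orbits close. By expansiveness, $v_0=\varphi_tu_0$ with $|t|<\zeta$, and (S1) forces $t=0$.

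Let $\nu(u,v)\leq\infty$ be the least number of moves between adjacent pairs that lead from $(u,v)$ to a pair at distance greater than $\delta$. The function $\nu$ is symmetric, and it changes by at most $1$ between adjacent pairs. By (S1), $\nu(u,u)=\infty$. By (C1), $\nu(u,v)\to\infty$ as $d(u,v)\to0$.

\begin{lemma}\label{lem-metric}
There are $0<\theta<1$ and a metric $\rho$ defining the topology of $S$ such that $\rho\leq\theta^\nu$.
\end{lemma}

\begin{proof}
A \emph{chain} is a finite sequence $u^0,\dots,u^p$ in $S$. Its \emph{width} is $\max_id(u^0,u^i)$. A chain of width at most $\delta$ can be \emph{pushed forward}: let $t\in(0,L)$ be the first positive time with $\varphi_tu^0\in K$, and replace each $u^i$ by the point $\varphi_{t_i}u^i\in S$ with $|t_i-t|\leq\zeta/2$. It can be pushed backward in the same way. A push replaces each pair $(u^i,u^j)$ by an adjacent one.

For each $\eps>0$ there is $N(\eps)\geq1$ such that any chain of width at least $\eps$ reaches a width greater than $\delta$ after at most $N(\eps)$ pushes. Otherwise, pushing in both directions and taking limits would give a sequence as in (E) with $d(u_0,v_0)\geq\eps$. In particular, $d(u,v)\geq\eps$ implies $\nu(u,v)\leq N(\eps)$.

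Define $\theta$ by $\theta^{N(\delta/4)}=1/2$, and let the \emph{weight} of a chain be $\sum_{i<p}\theta^{\nu(u^i,u^{i+1})}$. A push multiplies the weight by at most $1/\theta$. We show by induction on $p$ that every chain of width greater than $\delta$ has weight at least $1/2$.

This is clear if $d(u^i,u^{i+1})\geq\delta/4$ for some $i$, which covers the case $p=1$. Otherwise, let $i$ be the first index with $d(u^0,u^i)\geq\delta/4$. Then $d(u^0,u^i)<\delta/2$ and $0<i<p$. The chains $u^0,\dots,u^i$ and $u^i,\dots,u^p$ are both shorter and have width at least $\delta/4$. After at most $N(\delta/4)$ pushes, the induction hypothesis applies to each of them. So each has weight at least $1/4$, which completes the induction.

Let $\rho(u,v)$ be the infimum of the weights of the chains from $u$ to $v$. It is a pseudometric and $\rho\leq\theta^\nu$, so $\rho\to0$ as $d\to0$. If $d(u,v)\geq\eps$, any such chain has width at least $\eps$, so $\rho(u,v)\geq\theta^{N(\eps)}/2$.
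\end{proof}

\subsection{The time change}
Fix a $\rho$-Lipschitz function $\chi:S\to[0,1]$, equal to $1$ on $K$, with compact support $K'\subset S^*$. A \emph{crossing} of a point $x$ for a flow $\psi$ is a couple $(s,u)$ with $u=\psi_sx\in S$. We call $s$ its \emph{time}.

\begin{lemma}\label{lem-dates}
There are a flow $\psi$ with the same oriented orbits as $\varphi$ and a continuous function $q:S\to\RR$ with the following property. Call $s+q(u)$ the \emph{date} of a crossing $(s,u)$ for $\psi$. If two crossings of a point have times $s_1<s_2$, then the second date minus the first is
\begin{equation}\label{eq-dates}
 \sum_{\substack{\text{\rm crossings }(s,u)\\ s_1\leq s<s_2}}\chi(u).
\end{equation}
\end{lemma}

\begin{proof}
Let $k\geq0$ be a continuous, compactly supported function on $\RR$, positive on $[0,L]$, with integral $1$. In the sums below, $t$ ranges over the times at which the relevant $\varphi$-orbit meets $S$. For $x\in X$ and $u\in S$, set
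$$
 \alpha(x):=\sum_t\chi(\varphi_tx)\,k(t),\qquad
 q(u):=\sum_t\chi(\varphi_tu)\Bigl(\mathbf 1_{t<0}-\int_t^\infty k\Bigr).
$$
Only bounded times contribute. Both functions are continuous by (C1) and (C2). For $q$, the jump at $t=0$ is harmless, since $0$ is the only time in $[-2\zeta,2\zeta]$ that occurs. By (S3), $\alpha>0$. Define $\psi$ by $\psi_{\tau(x,t)}x=\varphi_tx$, where $\tau(x,t):=\int_0^t\alpha(\varphi_{t'}x)\,dt'$.

If $\varphi_{t_1}x\in S$, the date of the corresponding crossing is
\begin{align*}
 \tau(x,t_1)+q(\varphi_{t_1}x)
 &=\sum_t\chi(\varphi_tx)\Bigl(\int_{t-t_1}^tk+\mathbf 1_{t<t_1}-\int_{t-t_1}^\infty k\Bigr)\\
 &=\sum_t\chi(\varphi_tx)\Bigl(\mathbf 1_{t<t_1}-\int_t^\infty k\Bigr).
\end{align*}
Subtracting two such expressions gives \eqref{eq-dates}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-sync}}
From now on, crossings are taken for $\psi$. Let $\zeta'\leq1$ be a constant such that (S1) holds for $\psi$, and let $L':=(L+\zeta)\max\alpha$.

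\step{1}{The observables.}
Choose $R$ so that every point has a crossing in $K$ with date in $(-R,R)$. Let $\cO$ be the set of functions
$$
 c(x)=\sum_{\text{crossings }(s,u)\text{ of }x}\beta(s+q(u))\,\xi(u)\,\chi(u),
$$
where $\beta$ is $C^\infty$ with compact support in $(-R,R)$ and $\xi:S\to\RR$ is $\rho$-Lipschitz. These functions are continuous by (C1) and (C2). Replacing $x$ by $\psi_\sigma x$ subtracts $\sigma$ from all the dates. So $\dot c$ is obtained by replacing $\beta$ with $-\beta'$, which proves (O1).

The values $c(x)$, $c\in\cO$, determine the restriction to $(-R,R)\times S$ of the measure $\sum\chi(u)\,\delta_{(s+q(u),u)}$. This restriction is nonzero, and any of its atoms $(p,u)$ determines $x=\psi_{q(u)-p}u$. By \eqref{eq-dates}, its finitely many atoms have distinct dates. Hence $\dot c(x)\neq0$ for $\xi=1$ and a suitable $\beta$. This proves (O2).

\step{2}{The choice of $\sigma$.}
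Take a crossing $(s_0,u_0)$ of $x$ with $u_0\in K$ and $0\leq s_0\leq L'$. If $y$ is close to $x$, it has a crossing $(s_0',v_0)$ close to $(s_0,u_0)$, by (C1) and (C2). Let
$$
 \sigma:=\bigl(s_0+q(u_0)\bigr)-\bigl(s_0'+q(v_0)\bigr).
$$
This tends uniformly to $0$ with $d(x,y)$. The crossing $(s_0-\sigma,u_0)$ of $x'$ and the crossing $(s_0',v_0)$ of $y$ have the same date. We call them the \emph{base crossings}.

\step{3}{Matching the crossings.}
Say that a crossing $(s,u)$ of $x'$ and a crossing $(s',v)$ of $y$ are \emph{matched at time $s$} if $|s|\leq n$ and $|s-s'|\leq\zeta'$. By (S1), matching is an order-preserving partial bijection. The base crossings are matched when $x,y$ are close enough. If $\eps_0$ is small enough, then:
\begin{enumerate}[(a)]
\item every crossing of $x'$ or of $y$ in $K'$, with time in $[-n+1,n-1]$, is matched;
\item for matched crossings, $|s-s'|$ and $d(u,v)$ are as small as we wish, and in particular $d(u,v)\leq\delta$;
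\item if $(u,v)$ is matched at time $s$ with $|s|\leq n-L'$, then every adjacent pair is matched at a time within $L'$ of $s$.
\end{enumerate}
Items (a) and (b) follow from (C2) and (C1) for $\psi$, applied to $\psi_sx'$ and $\psi_sy$. For (c), let $(\varphi_tu,\varphi_{t'}v)$ be an adjacent pair. By (b) and (C1), $|t-t'|$ is small. So the times $s+\tau(u,t)$ and $s'+\tau(v,t')$ of the new crossings differ by at most $\zeta'$. Moreover $|\tau(u,t)|\leq L'$.

By (b) and (c), a pair matched at time $s$ has $\nu(u,v)\geq(n-|s|)/L'$. Define $\lambda$ by $e^{-\lambda L'}=\theta$. Lemma~\ref{lem-metric} gives
\begin{equation}\label{eq-matched}
 \rho(u,v)\leq e^{-\lambda(n-|s|)}.
\end{equation}

\step{4}{Comparing the dates.}
Consider crossings matched at time $s$ with $|s|\leq n-2$. Compute their dates from those of the base crossings by \eqref{eq-dates}. By (a), unmatched crossings contribute nothing. So the two dates differ by at most $\sum|\chi(u)-\chi(v)|$, summed over the matched pairs with times between $s_0-\sigma$ and $s$. These times are $2\zeta'$-separated, and $s_0-\sigma$ is bounded. Since $\chi$ is $\rho$-Lipschitz, \eqref{eq-matched} bounds this sum by $Ce^{-\lambda(n-|s|)}$.

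Now let $c\in\cO$ and $R':=R+\max|q|$. The sums defining $c(\psi_sx')$ and $c(\psi_sy)$ involve boundedly many crossings, all with times within $R'$ of $s$. If $|s|\leq n-R'-3$, every nonzero term is matched. The estimate on the dates and \eqref{eq-matched} then give the inequality in (O3). For the other values of $s$, it holds because $c$ is bounded. \qed

\section{Hyperbolic models of flows}\label{s-flows}

We prove the second part of the Main Theorem. By (H1), (H2), (H3) and polynomial approximation, it suffices to show the following.

\begin{theorem}
The flow $\psi$ of Proposition~\ref{prop-sync} is conjugate to a hyperbolic set of a $C^1$ vector field on some $\RR^N$.
\end{theorem}

\begin{proof}$ $

\step{1}{The embedding.}
By (O2) and compactness, there are a finite vector $c_0$ of elements of $\cO$ and $\eta>0$ such that $\dot c_0$ never vanishes and $|c_0(x)-c_0(y)|\geq\eta$ whenever $d(x,y)\geq\eps_0$.

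Let $x,y$ be close, take $\sigma,x',n$ from (O3), and set $w:=e^{-\lambda n/2}$. If $n<\infty$, then for one choice of sign the function $\Delta(t):=c_0(\psi_{\pm t}x')-c_0(\psi_{\pm t}y)$ satisfies the hypotheses of Lemma~\ref{lem-Laplace}, with uniform constants. Apply the lemma with $\kappa=\lambda/2$ and define
$$
 a_j(x):=\int_0^\infty e^{-\kappa_jt}c_0(\psi_{-t}x)\,dt,\qquad
 b_j(x):=\int_0^\infty e^{-\kappa_jt}c_0(\psi_tx)\,dt .
$$
Write $a:=(a_j)_j$ and $b:=(b_j)_j$. Along $\psi$,
\begin{equation}\label{eq-ode}
 \dot a_j=c_0-\kappa_ja_j,\qquad\dot b_j=\kappa_jb_j-c_0 .
\end{equation}
The lemma gives $|(a,b)(y)-(a,b)(x')|\geq\eta'w$, and this is trivial if $n=\infty$. Also, (O3) gives $|c_0(y)-c_0(x')|\leq Cw^2$. Since $x'=\psi_\sigma x$ and $\sigma$ is small, we get
\begin{align*}
 |c_0(y)-c_0(x)|&\geq\tfrac12\min|\dot c_0|\cdot|\sigma|-Cw^2,\\
 |(a,b)(y)-(a,b)(x)|&\geq\eta'w-C|\sigma| .
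\end{align*}
As $w\to0$ with $d(x,y)$, there is $\eps_1>0$ such that
\begin{equation}\label{eq-flow-lower}
 d(x,y)<\eps_1\implies|\sigma|+w\leq C\,|(c_0,a,b)(y)-(c_0,a,b)(x)| .
\end{equation}
If $\sigma=w=0$, then $x=y$ by (O3) and (O2). So $(c_0,a,b)$ separates distinct points at distance less than $\eps_1$. By (O2) and compactness, we can append finitely many elements of $\cO$ to $c_0$ to get a vector $c$ that separates points at distance at least $\eps_1$. We do not change $a$ and $b$. Then $\Phi:=(c,a,b):X\to\RR^N$ is injective.

\step{2}{The vector field.}
Let $P(x)$ be the linear map that sends $\dot c(x)$ to $\ddot c(x)$ and equals $-\id$ on $\dot c(x)^\perp$. It depends continuously on $x$. By (O1) and (O3),
\begin{align*}
 c(y)-c(x)&=\sigma\dot c(x)+O(\sigma^2+w^2),\\
 \dot c(y)-\dot c(x)&=\sigma\ddot c(x)+O(\sigma^2+w^2).
\end{align*}
With \eqref{eq-flow-lower}, this gives
$$
 \dot c(y)-\dot c(x)-P(x)\bigl(c(y)-c(x)\bigr)=O\bigl(|\Phi(y)-\Phi(x)|^2\bigr).
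$$
By (W2), there is a $C^1$ map $W$ on $\RR^N$ with $W\circ\Phi=\dot c$ and $DW(\Phi(x))=(P(x),0,0)$. Using $c,c_0,a_j,b_j$ also as names for the coordinates of $\RR^N$, define
$$
 V:=\bigl(W,\ (c_0-\kappa_ja_j)_j,\ (\kappa_jb_j-c_0)_j\bigr).
$$
By \eqref{eq-ode}, $\Phi$ conjugates $\psi$ to the flow of $V$ on $\Phi(X)$.

\step{3}{Hyperbolicity.}
Along an orbit in $\Phi(X)$, the linearized equation for a vector $v=(\hat c,\hat a,\hat b)$ is
$$
 \tfrac d{dt}\hat c=P\hat c,\qquad
 \tfrac d{dt}\hat a_j=\hat c_0-\kappa_j\hat a_j,\qquad
 \tfrac d{dt}\hat b_j=\kappa_j\hat b_j-\hat c_0 .
$$
The subspace $E^u:=\{\hat c=0,\ \hat a=0\}$ is invariant and exponentially contracted in the past.

Given a solution $v$, write $\hat c=\mu\dot c+z$ with $\mu\in\RR$ and $z\perp\dot c$. The first equation becomes $\dot\mu\,\dot c+\dot z=-z$. Taking scalar products with $z$ and with $\dot c$, we get
$$
 |z(t)|=e^{-t}|z(0)|,\qquad\dot\mu\,|\dot c|^2=\langle z,\ddot c\rangle .
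$$
So $\mu(t)$ converges exponentially fast to a limit $\mu_\infty$. Since $V$ is itself a solution, we may subtract $\mu_\infty V$ from $v$. Then $\hat c$ decays exponentially as $t\to+\infty$, and so does $\hat a$. After further subtracting a unique solution in $E^u$, we have
$$
 \hat b_j(t)=\int_0^\infty e^{-\kappa_js}\,\hat c_0(t+s)\,ds,
$$
which also decays exponentially. All these estimates are uniform, and the two subtracted vectors depend linearly on $v(0)$ and continuously on the base point.

We have thus built a continuous field of projections onto $\RR V\oplus E^u$ whose kernel $E^s$ is uniformly exponentially contracted in the future. This kernel is invariant, because it consists exactly of the vectors whose forward images tend to $0$.
\end{proof}

\section{Applications to Axiom A systems}\label{s-axiomA}

The Main Theorem says nothing about the dynamics away from the hyperbolic set. We remove all other recurrence by adding a variable. It has a pair of fixed points near the hyperbolic set and drifts to infinity elsewhere.

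\begin{proof}[Proof of Theorem~\ref{thm-axiomA}]
Clearly (iii) implies (ii). By (H1), (H2) and (H4), each of (ii) and (iv) implies (i), and basic sets are transitive Smale spaces.

Assume (i). The Main Theorem gives a locally maximal hyperbolic set $\Lambda$ of a polynomial H\'enon map $H_U$, conjugate to $T$. Periodic points are dense in $\Lambda$ by (H2).

\step{1}{A diffeomorphism of a sphere.}
The map $H_U$ is the rotation $(q,p)\mapsto(-p,q)$ followed by the shear $(q,p)\mapsto(q+\nabla U(p),p)$, so it is isotopic to the identity. Cut off the time-dependent vector field of this isotopy outside a large ball. We obtain a smooth isotopy $(F_s)_{0\leq s\leq1}$ of $\Sph^{2N}$ with $F_0=\id$ and $F:=F_1$ equal to $H_U$ near $\Lambda$. Let $\cU$ be an isolating neighborhood of $\Lambda$ for $F$. Choose the following $C^\infty$ maps:
\begin{itemize}
\item $\omega:\Sph^{2N}\to[0,1]$, equal to $0$ near $\Lambda$ and to $1$ outside $\cU$;
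\item $\beta:\RR\to[0,1]$, compactly supported and equal to $1$ on $[-2,2]$;
\item an increasing diffeomorphism $h$ of $\RR$, with $h(t)=t+3$ for large $|t|$, whose only fixed points are $\pm1$, and with $h'(-1)<1<h'(1)$.
\end{itemize}
Define a diffeomorphism $f$ of $\Sph^{2N}\times\RR$ by
$$
 f(x,t):=\bigl(F_{\beta(t')}(x),\,t'\bigr),\qquad t':=(1-\omega(x))\,h(t)+\omega(x)(t+3).
$$
For large $|t|$, $f(x,t)=(x,t+3)$. In the coordinate $e^tx\in\RR^{2N+1}\setminus\{0\}$, this is multiplication by $e^3$. So $f$ extends to a $C^\infty$ diffeomorphism of $\Sph^{2N+1}$, with a hyperbolic source at $0$ and a hyperbolic sink at $\infty$.

\step{2}{Proof of (iv).}
We have $t'>t$ whenever $|t|>1$. Hence a point with $t>1$ tends to the sink in the future, and a point with $t<-1$ tends to the source in the past. Along an orbit that stays in $\{|t|\leq1\}$, we have $\omega<1$, so the first coordinate is an $F$-orbit contained in $\cU$, hence in $\Lambda$. Thus the complement of the two basins is $\Lambda\times[-1,1]$. Near this set, $f=F\times h$.

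Apart from the sink and the source, no point of these basins is chain recurrent. By Conley's theorem, every other chain recurrence class is chain transitive for $F\times h$ on $\Lambda\times[-1,1]$. It therefore lies in one of the sets $\Lambda_\pm:=\Lambda\times\{\pm1\}$. These two sets are hyperbolic and have dense periodic points. So $f$ is Axiom A, with non-wandering set $\{0,\infty\}\cup\Lambda_-\cup\Lambda_+$.

The stable and unstable manifolds through any point are transverse. This is obvious in the two basins. At a point of $\Lambda\times[-1,1]$, the space $E^s$ of $F$ is contracted in the future, $E^u$ is contracted in the past, and $\partial_t$ is contracted in at least one direction of time. So $f$ is structurally stable, by Robbin's theorem \cite{Robbin}. If $T$ is transitive, $\Lambda_-$ is a basic set, which gives the last assertion of the theorem.

\step{3}{Proof of (iii).}
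Let $\omega':\RR^{2N+1}\to[0,1]$ be smooth, equal to $0$ near $\Lambda_-$ and to $1$ near $\{0\}\cup\Lambda_+$. Define a diffeomorphism of $\RR^{2N+1}\times\RR$ by
$$
 \tilde f(z,s):=\bigl(f(z),\ (1-\omega'(z))\,s/2+\omega'(z)(s+1)\bigr).
$$
Let $(z,s)$ be non-wandering. There are orbit segments of lengths $n_k\geq1$ whose two ends converge to $(z,s)$. Their projections to the sphere accumulate only on the chain recurrence class of $z$, which lies in $\{0\}$, $\Lambda_-$ or $\Lambda_+$. For large $k$, the last coordinate is therefore either multiplied by $2^{-n_k}$ or increased by $n_k$ along the segment. This forces $z\in\Lambda_-$ and $s=0$. So the non-wandering set of $\tilde f$ is the hyperbolic set $\Lambda_-\times\{0\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-flows}]
The conditions are necessary by (H1), (H2) and (H4). Conversely, the Main Theorem and a cut-off give a $C^\infty$ vector field $V$ on $\Sph^N$ with a transitive, locally maximal hyperbolic set $\Lambda$ that is orbit equivalent to the given flow.

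Take $\cU$, $\omega$ and $\beta$ as above, with the closure of $\{\omega<1\}$ in the interior of $\cU$. Choose $Q>0$ so large that an orbit of $V$ needs time more than $2/Q$ to go from the complement of $\cU$ to $\{\omega<1\}$. Let $g:\RR\to\RR$ be smooth, equal to $Q$ for large $|t|$, with simple zeros at $\pm1$ and no other zeros. On $\Sph^N\times\RR$, consider
$$
 \dot x=\beta(t)V(x),\qquad\dot t=(1-\omega(x))\,g(t)+Q\,\omega(x).
$$
This vector field extends to $\Sph^{N+1}$ with a hyperbolic source and a hyperbolic sink, and $\dot t>0$ when $|t|>1$. An orbit that stays in $\{|t|\leq1\}$ cannot remain in $\{\omega=1\}$ for time more than $2/Q$. Its first coordinate therefore stays in $\cU$, hence in $\Lambda$. As in Step 2, the non-wandering set consists of the source, the sink, and the two basic sets $\Lambda\times\{\pm1\}$.
\end{proof}

\section{Bowen's problem}\label{s-Bowen}

We prove Theorem~\ref{thm-Bowen}. The previous results reduce it to the recognition of three topological properties, which we express by formulas.

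Consider sentences built with Boolean connectives and quantifiers from two kinds of variables: integers $i,j,\dots$, and sequences $x,y,\dots$ indexed by $\ZZ$ with values in a fixed finite alphabet. The atomic formulas are $i<j$ and $x_i=a$, where $a$ is a letter. We call these sentences \emph{monadic}. By B\"uchi's theorem \cite{Buchi}, their truth is decidable by an algorithm. The theorem is usually stated over $\mathbb N$, and one views $\ZZ$ as two copies of $\mathbb N$.

For an interval $I\subset\ZZ$, write $x\approx_Iy$ if $B(x_n,y_n)=1$ for all $n\in I$. The conditions $x\in\Sigma_A$ and $x\approx_Iy$, where $I$ is given by its endpoints, are monadic formulas computable from $A$ and $B$. So we can decide whether $\approx$ is reflexive, symmetric, or transitive on $\Sigma_A$.

Assume that $\approx$ is an equivalence relation and that $\Sigma_A\neq\emptyset$. The relation is closed, so $X:=\Sigma_A/{\approx}$ is compact and metrizable. Let $\pi:\Sigma_A\to X$ be the projection and $T$ the induced homeomorphism. By compactness:
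\begin{enumerate}
\item for each finite interval $I$, there is $\eps>0$ such that $d(\pi x,\pi y)\leq\eps$ implies $x\approx_Iy$;
\item for each $\eps>0$, there is a finite interval $I$ such that $x\approx_Iy$ implies $d(\pi x,\pi y)\leq\eps$.
\end{enumerate}
Item (1) with $I=\{0\}$ shows that $T$ is expansive, as observed in \cite{Fried}. Let $\Sigma_1,\dots,\Sigma_k$ be the irreducible components of $\Sigma_A$. They are subshifts of finite type computable from $A$.

\begin{lemma}\label{lem-monadic}$ $
\begin{enumerate}[(i)]
\item $T$ has local product structure if and only if, for all $i\leq j$, there is a finite interval $I'$ such that
$$
 \forall x,y\in\Sigma_A\quad x\approx_{I'}y\implies\exists z\in\Sigma_A\quad z\approx_{[i,\infty)}x\ \text{ and }\ z\approx_{(-\infty,j]}y .
$$
\item Periodic points are dense in $X$ if and only if $\pi(\Sigma_1\cup\dots\cup\Sigma_k)=X$.
\item $T$ is transitive if and only if $\pi(\Sigma_l)=X$ for some $l$.
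\end{enumerate}
\end{lemma}

\begin{proof}
Assume local product structure. Given $I=[i,j]$, take $\eps$ from (1), the corresponding $\delta$ from the definition, and then $I'$ from (2) applied to $\delta$. If $x\approx_{I'}y$, some $\pi z$ is $\eps$-close to the orbit of $\pi x$ in the future and to that of $\pi y$ in the past. Applying (1) along the orbits gives the condition in (i).

Conversely, given $\eps$, take $I=[i,j]$ from (2), then $I'$ from the condition, and then $\delta$ from (1) applied to $I'$. If $d(\pi x,\pi y)\leq\delta$, the point $\pi z$ has the required property, by (2).

For (ii) and (iii), note that the $\omega$-limit set of any $x\in\Sigma_A$ lies in a single $\Sigma_l$ and projects onto the $\omega$-limit set of $\pi x$. This gives the ``only if'' parts. The converses hold because each $\Sigma_l$ is transitive and has dense periodic points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-Bowen}]
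The three conditions in Lemma~\ref{lem-monadic} are monadic sentences, hence decidable. For instance, $\pi(\Sigma_l)=X$ reads: $\forall x\in\Sigma_A\ \exists z\in\Sigma_l\ \ x\approx z$.

By the Main Theorem and (H2), property (a) is equivalent to local product structure. By Theorem~\ref{thm-axiomA}, (b) is equivalent to local product structure together with density of periodic points, and (c) to local product structure together with transitivity.
\end{proof}

\appendix

\section{Non-invertible maps}

A continuous surjection $T:X\to X$ is \emph{positively expansive} if, for some $\eps>0$, $\sup_{n\geq0}d(T^nx,T^ny)\leq\eps$ implies $x=y$.

\begin{theorem}
Every positively expansive map is conjugate to the restriction of a polynomial map $f:\RR^N\to\RR^N$ to a compact invariant set on which $Df$ is invertible and $\|(Df)^{-1}\|<1$.
\end{theorem}

\begin{proof}
By Reddy's theorem \cite{Reddy}, we can choose the metric so that $d(Tx,Ty)\geq e^\lambda d(x,y)$ whenever $d(x,y)\leq\eps$, for some $\lambda,\eps>0$. Steps 1 and 2 of the proof of Theorem~\ref{thm-constant} then apply with nonnegative times only and $r=1$. They show that $b:=(b_j)_j$ is injective and that $|c(x)-c(y)|\leq C|b(x)-b(y)|^2$. Let $E$ be the diagonal matrix with entries $e^{\kappa_j}$. By (W1),
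$$
 b=E^{-1}\,b\circ T+G\circ b,
$$
where $G$ is $C^1$ and $DG=0$ on $b(X)$.

Fix a small closed ball around $b$ in $C^0(X,\RR^N)$. If $\tilde G$ is a polynomial that is $C^1$ close enough to $G$ near $b(X)$, then $u\mapsto E^{-1}u\circ T+\tilde G\circ u$ is a contraction of this ball. Its fixed point $\tilde b$ satisfies $\tilde b\circ T=f\circ\tilde b$, where $f(q):=E(q-\tilde G(q))$. Since $D\tilde G$ is small on $\tilde b(X)$, we have $\|(Df)^{-1}\|<1$ there. If $\tilde b(x)=\tilde b(y)$, then $b(T^nx)$ and $b(T^ny)$ are close for all $n\geq0$, so $x=y$.
\end{proof}

\section{Application to hyperbolic groups}

We prove Corollary~\ref{cor-groups}. Let $\Gamma$ be a torsion-free non-elementary hyperbolic group, and let $\partial^2\Gamma$ be the set of ordered pairs of distinct points of its boundary. We use the following facts from \cite[Secs.~8.2 and~8.3]{Gromov} and \cite{Mineyev}.

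The space $\hat X:=\partial^2\Gamma\times\RR$ has a proper metric inducing the product topology, and a properly discontinuous, cocompact, isometric action of $\Gamma$. This action covers the diagonal action on $\partial^2\Gamma$ and commutes with the translation flow $\varphi$. The orbit maps $\Gamma\to\hat X$ are quasi-isometries, and the flow lines $t\mapsto(\xi^-,\xi^+,t)$ are uniform quasi-geodesics from $\xi^-$ to $\xi^+$. The Gromov geodesic flow is the induced flow on $X:=\Gamma\backslash\hat X$. It is transitive and has no fixed point. Since $\Gamma$ is torsion-free, $\hat X\to X$ is a locally isometric covering.

It remains to check the other two hypotheses of Theorem~\ref{thm-flows}. Cocompactness and the product topology give:
\begin{itemize}
\item[$(*)$] if two points of $\hat X$ are close enough and their flow lines have the same set of endpoints, then one is the image of the other under a short time of the flow.
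\end{itemize}

\emph{Expansiveness.} Suppose that $\varphi_{h(t)}y$ stays close to $\varphi_tx$ for all $t$. Then the same holds for suitable lifts to $\hat X$. The lifted flow lines have the same set of endpoints, and $(*)$ applies.

\emph{Local product structure.} Lift two close points to close points $x=(\xi^-,\xi^+,s)$ and $y=(\eta^-,\eta^+,s')$ in a fixed compact set. Then $z:=(\eta^-,\xi^+,s)$ is close to both. By stability of quasi-geodesics, the forward orbit of $x$ lies within a uniform distance $R$ of the flow line of $z$.

We claim that, given $\eps>0$, it lies within $\eps$ of that line when $d(x,z)$ is small enough. If not, there are such pairs $x_k,z_k$ with $d(x_k,z_k)\to0$, and times $t_k\geq0$ at which $\varphi_{t_k}x_k$ is at distance at least $\eps$ from the line of $z_k$. By uniform continuity, $t_k\to\infty$. Translate $\varphi_{t_k}x_k$ into a compact set and pass to the limit. We get two distinct flow lines with the same forward endpoint, one of which lies entirely within distance $R$ of the other. They then have the same backward endpoint too, a contradiction.

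Now set $h(0):=0$ and, for each integer $k\geq1$, choose $h(k)$ with $d(\varphi_{h(k)}z,\varphi_kx)\leq\eps$. By $(*)$, $h(k+1)-h(k)$ is close to $1$ when $\eps$ is small. Affine interpolation gives the required reparametrization for $t\geq0$. The same argument applies to $y$ and $t\leq0$. \qed

\end{document}
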